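\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\dist}{dist}

\newcommand{\R}{{\mathbb R}}
\newcommand{\av}[1]{\langle #1\rangle}
\let \e=\varepsilon
\let \O=\Omega
\let \La=\Lambda
\let \si=\sigma
\let \ka=\kappa
\let \ga=\gamma

\begin{document}
\title[Weighted estimates imply sparse bounds]
{On sparse bounds as a consequence of weighted estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the principle that sparse bounds imply weighted estimates. Every linear, sublinear or multilinear
operator that is bounded for all weights of a Muckenhoupt type class has sparse bounds in the corresponding open range of exponents, and we find the
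sharp rate of growth of the constants near the boundary of this range. The method also shows that sparse bounds interpolate without
loss, and that the operators having sparse bounds form an inverse-closed algebra.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the question of which operators can be dominated by sparse ones.
For Calder\'on-Zygmund operators with Dini kernels such a domination is due to M.~Lacey \cite{La}, and in a quantitative form to
T.~Hyt\"onen, L.~Roncal and O.~Tapiola~\cite{HRT}. A.~Lerner~\cite{Le} gave a short proof, which applies to any sublinear
operator of weak type whose grand maximal truncation is of weak type, too. Weighted estimates follow as a corollary.

Sparse bounds, mostly in a dual form, are now known for non-integral singular operators \cite{BFP}, rough singular integrals
\cite{CCDO,CW,W}, the bilinear Hilbert transform \cite{CDO}, spherical maximal functions \cite{La2} and many other operators. There are also several
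general sufficient conditions \cite{BRS,CCDO,CDPV,LO}, stated in terms of truncations or of single scale pieces of the operator.
In these works one passes from a sparse bound to weighted inequalities, and the former is regarded as the stronger statement.
In the opposite direction, necessary conditions of $L^p$-improving type were found in \cite{BRS,CDPV}. As far as we know, it has not been
shown that weighted inequalities alone yield a sparse bound.

We show that they do, without any assumption on a kernel or on truncations. Here is the simplest case of Theorem \ref{main}.
Suppose that a linear or sublinear operator $T$ satisfies $\|T\|_{L^2(w)}\le \varphi([w]_{A_2})$ for all $w\in A_2$, with $\varphi$ non-decreasing. Then for
$1<r\le 4/3$ and all bounded compactly supported $f,g$ there is a sparse family ${\mathcal S}$ such that
$$
\int|Tf||g|\le c_n\Big(\varphi(1)+\frac{\varphi(c_nr')}{\sqrt{r'}}\Big)\sum_{Q\in{\mathcal S}}
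\Big(\frac1{|Q|}\int_Q|f|^r\Big)^{1/r}\Big(\frac1{|Q|}\int_Q|g|^r\Big)^{1/r}|Q|.
$$
The theorem covers also the limited range classes $A_{p/r}\cap RH_{(s'/p)'}$ and their multilinear versions.
Thus, in the open range of exponents, sparse bounds and weighted estimates are equivalent (Corollary \ref{equiv}).

The growth of the constant as $r\to 1$ is sharp. In particular, the linear $A_2$ bound does not imply a sparse bound with $r=1$, so the endpoint and
pointwise results in the works above do not follow from one-weight estimates. With two weights there is an equivalence with no loss in the exponents
(Theorem \ref{two}).

We also obtain two structural results. Sparse bounds satisfy an exact Riesz-Thorin theorem (Theorem \ref{interp}). Next, the
operators on $L^p$ having a non-trivial sparse bound are characterized by their commutators with $BMO$, and they form an algebra closed under taking inverses
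(Theorem \ref{wiener}).

Everything rests on a testing condition that is both necessary and sufficient for a sparse bound (Lemma \ref{crit}).
Its proof follows the recursive scheme of \cite{La,Le}, and the test functions are modelled on the localized spaces of
J.~Conde-Alonso, A.~Culiuc, F.~Di~Plinio and Y.~Ou~\cite{CCDO}. The new point is that, by the familiar device of random selectors, the truncated form arising
in the recursion is an average of values of the original form on functions with separated supports. For such functions a suitable weight can be written down
explicitly, in the spirit of the constructions of R.~Coifman and R.~Rochberg \cite{CR} and of J.L.~Rubio de Francia~\cite{R}.

\section{Main definitions}
\subsection{Sparse bounds}
Cubes are half-open, with sides parallel to the axes, and $\ell_Q$ is the side length of $Q$. Distances in $\R^n$ are taken in the maximum norm. Set
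$$\av{f}_{r,Q}=\Big(\frac1{|Q|}\int_Q|f|^r\Big)^{1/r},\quad \av{f}_Q=\av{f}_{1,Q},\quad M_rf(x)=\sup_{Q\ni x}\av{f}_{r,Q},$$
and $M=M_1$. A family of cubes ${\mathcal S}$ is called sparse if one can choose pairwise disjoint measurable sets $E_Q\subset Q$, $Q\in{\mathcal S}$, with
$|E_Q|\ge \frac{1}{2\cdot 3^n}|Q|$.

Let $L^\infty_c$ be the space of complex-valued bounded functions with compact support. Throughout, $m\ge 2$ and $\La$ is an $m$-linear form on $(L^\infty_c)^m$.
An $(m-1)$-linear operator $T$ is identified with the form $\int T(f_1,\dots,f_{m-1})f_m$. We call $\La$ \emph{bounded} if
$|\La(\vec f\,)|\le C\prod_j\|f_j\|_{L^{p_j}}$ for some $1<p_j<\infty$ with $\sum_j1/p_j=1$.

Let $\vec r\in[1,\infty)^m$. Unless stated otherwise, we assume that $\sum_j1/r_j>1$. Define
$${\mathcal A}_{\vec r,{\mathcal S}}(\vec f\,)=\sum_{Q\in{\mathcal S}}|Q|\prod_{j=1}^m\av{f_j}_{r_j,Q}.$$
We say that $\La$ has an \emph{$\vec r$-sparse bound} if there is $C$ such that for every $\vec f\in(L^\infty_c)^m$ one has
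$|\La(\vec f\,)|\le C{\mathcal A}_{\vec r,{\mathcal S}}(\vec f\,)$ for some sparse ${\mathcal S}$. The infimum of such $C$ is denoted by $\|\La\|_{\vec r}$.
Integration over the sets $E_Q$ gives
\begin{equation}\label{max}
{\mathcal A}_{\vec r,{\mathcal S}}(\vec f\,)\le 2\cdot 3^n\int_{\R^n}{\mathcal M}_{\vec r}\vec f,\qquad
{\mathcal M}_{\vec r}\vec f(x)=\sup_{Q\ni x}\prod_{j=1}^m\av{f_j}_{r_j,Q}.
\end{equation}
In particular, a form with an $\vec r$-sparse bound is bounded.

\subsection{Weights}
Call $\vec p$ \emph{admissible} for $\vec r$ if $r_j<p_j<\infty$ and $\sum_j1/p_j=1$. For such $\vec p$ put
$$\frac1{t_j}=\frac1{r_j}-\frac1{p_j},\qquad \ka=\sum_{j=1}^m\frac1{t_j},\qquad \ga=\ka-\min_j\frac1{t_j}.$$
A \emph{weight tuple} is a tuple $\vec v=(v_1,\dots,v_m)$ of positive measurable functions with $\prod_jv_j=1$. Its characteristic is
$$[\vec v\,]=\sup_Q\prod_{j=1}^m\av{v_j}_{t_j,Q}\ge 1.$$
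Up to notation, these are the classes studied in \cite{LMO,N}. The weighted estimate we deal with is
\begin{equation}\label{W}
|\La(\vec f\,)|\le \varphi([\vec v\,])\prod_{j=1}^m\|f_j/v_j\|_{L^{p_j}}\qquad(\vec f\in (L^\infty_c)^m),
\end{equation}
where $\varphi:[1,\infty)\to[0,\infty]$ is non-decreasing.

If $m=2$, $\vec r=(r,s)$, $\vec p=(p,p')$ and $\vec v=(w^{-1/p},w^{1/p})$, then (\ref{W}) means that $\|T\|_{L^p(w)}\le\varphi([\vec v\,])$, and $[\vec v\,]$ is finite
exactly when $w\in A_{p/r}\cap RH_{(s'/p)'}$. For $s=1$ we have $[\vec v\,]^p=[w]_{A_{p/r}}$.

\subsection{Test tuples}
Let $\O$ be an open set of finite measure, and $d(x)=\dist(x,\R^n\setminus\O)$. Denote by ${\mathcal W}(\O)$ the family of maximal standard dyadic cubes $P$ with
$9P\subset\O$. These cubes partition $\O$, and
\begin{equation}\label{whit}
4\ell_P\le d(x)\le 10\ell_P\qquad(x\in P).
\end{equation}
Hence $3\ell_P\le d\le 11\ell_P$ on $3P$, and each cube $3P$ meets at most $c_n$ cubes $3P'$, $P'\in{\mathcal W}(\O)$.

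Let $\vec r\in[1,\infty)^m$ be arbitrary, and let $f_1,\dots,f_m\in L^\infty_c$ vanish outside a cube $Q$. We call $\vec f$ an \emph{$\vec r$-test tuple on $Q$}
if either $|f_j|\le 1$ for all $j$ (the first kind), or there is an open set $\O$ with $|\O|\le|Q|$ and with the following properties (the second kind):
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item for every $j$ we have $|f_j|\le 1$ a.e. outside $\O$, and $\av{f_j}_{r_j,P}\le 1$ for all $P\in{\mathcal W}(\O)$;
\item there are indices $i\ne k$ and disjoint measurable sets $X,Y$ such that $f_i$ vanishes outside $X$, $f_k$ vanishes outside $Y$, and
$$\max(d(x),d(y))\le 11|x-y|\qquad(x\in X,\ y\in Y).$$
\end{enumerate}
In both cases
\begin{equation}\label{mass}
\int|f_j|^{r_j}\le 2|Q|.
\end{equation}
Denote by ${\mathcal T}_{\vec r}(\La)$ the supremum of $|\La(\vec f\,)|/|Q|$ over all cubes $Q$ and all $\vec r$-test tuples on $Q$.

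\section{The main theorem}

\begin{theorem}\label{main}
Let $\vec p$ be admissible for $\vec r$. Assume that $\La$ satisfies (\ref{W}) for all weight tuples whose components are bounded above and away from zero.
For $0<\e\le1$ define $\vec\rho$ by
$$\frac1{\rho_j}=\frac1{p_j}+\frac1{(1+\e)t_j}.$$
Then
\begin{equation}\label{mainest}
\|\La\|_{\vec\rho}\le c_{n,m}\Big(\varphi(1)+\e^{\ga}\varphi\big(c_n^{\ka}\e^{-\ga}\big)\Big).
\end{equation}
\end{theorem}

The estimate in the Introduction corresponds to $m=2$ and $p_j=t_j=2$. Then $\ka=1$, $\ga=1/2$, $[\vec v\,]^2=[w]_{A_2}$ and $\rho_j'=2(1+\e)/\e$.
For sublinear operators see Remark \ref{sub}.

\begin{cor}\label{equiv}
Given $\vec r$, the following conditions are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item for some admissible $\vec p$ and some finite $\varphi$, (\ref{W}) holds whenever $[\vec v\,]<\infty$;
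\item $\La$ has a $\vec\rho$-sparse bound whenever $\rho_j>r_j$ for all $j$ and $\sum_j1/\rho_j>1$;
\item for every admissible $\vec p$ there is a finite $\varphi$ such that (\ref{W}) holds whenever $[\vec v\,]<\infty$.
\end{enumerate}
\end{cor}

Indeed, (i) implies (ii) by Theorem \ref{main}, since $\rho_j\to r_j$ as $\e\to0$ and the averages increase with the exponent.
The implication (ii)$\Rightarrow$(iii) is known; its short proof is recalled in the Appendix. The equivalence of (i) and (iii) is a case of the extrapolation theorems in \cite{LMO,N}, which we do not use.

We begin with some geometry. Given a test tuple of the second kind, call a cube $R$ \emph{large} if $d\le 100\ell_R$ on $R$, and \emph{small} otherwise.
A cube containing a large cube is large, since $d$ is $1$-Lipschitz.

\begin{lemma}\label{geom} Let $\vec f$ be an $\vec r$-test tuple of the second kind.
\begin{enumerate}
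\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $R$ is large, then every $P\in{\mathcal W}(\O)$ meeting $R$ lies in $51R$, and $\av{|f_j|^{r_j}}_R\le 51^n$ for all $j$.
\item If $R$ is small, then one of the functions $f_i,f_k$ vanishes on every small cube meeting $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $R$ is large and $P$ meets $R$, then $\ell_P\le 25\ell_R$ by (\ref{whit}). Together with (a), this gives (i).

Let $R$ be small. Take $x\in R$ with $d(x)>100\ell_R$, and set $R^*=\{y:|y-x|\le d(x)/25\}$. For $y,z\in R^*$,
$$11|y-z|\le\frac{22}{25}d(x)<d(y).$$
By (b), $R^*$ misses one of the sets $X,Y$. If a small cube $R'$ meets $R$, then $100\ell_{R'}<d(x)+\ell_R+\ell_{R'}$. Hence $\ell_{R'}<d(x)/50$ and $R'\subset R^*$.
\end{proof}

The next lemma is the main tool of the paper.

\begin{lemma}\label{crit}
For every bounded form $\La$,
$$\|\La\|_{\vec r}\le c_{n,m}{\mathcal T}_{\vec r}(\La)\quad\text{and}\quad {\mathcal T}_{\vec r}(\La)\le c_{n,\vec r}\|\La\|_{\vec r}.$$
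\end{lemma}

\begin{proof}
We start with the second inequality. Let $\vec f$ be a test tuple on $Q$. Then ${\mathcal M}_{\vec r}\vec f\le 51^{nm}$. For the first kind this is obvious, and for the second kind
it follows from Lemma \ref{geom}, because small cubes contribute zero. If $x\notin 3Q$, then (\ref{mass}) yields
$${\mathcal M}_{\vec r}\vec f(x)\le c_{n,m}\Big(\frac{\ell_Q}{\dist(x,Q)}\Big)^{n\sum_j1/r_j}.$$
Thus $\int{\mathcal M}_{\vec r}\vec f\le c_{n,\vec r}|Q|$, and it remains to apply (\ref{max}).

Turn to the first inequality. Write ${\mathcal T}={\mathcal T}_{\vec r}(\La)$ and fix $\vec f\in(L^\infty_c)^m$. For a dyadic cube $Q$ set
$$\La_Q=\La(f_1\chi_Q,f_2\chi_{3Q},\dots,f_m\chi_{3Q}).$$
Since $\La$ is bounded, $|\La_Q|\le C|Q|$ with $C$ depending on $\La$ and $\vec f$, but not on~$Q$.
We claim that every dyadic $Q$ contains a family ${\mathcal P}$ of pairwise disjoint dyadic cubes with $\sum_{P\in{\mathcal P}}|P|\le\frac12|Q|$ and
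\begin{equation}\label{rec}
\Big|\La_Q-\sum_{P\in{\mathcal P}}\La_P\Big|\le c_{n,m}{\mathcal T}\,|Q|\prod_{j=1}^m\av{f_j}_{r_j,3Q}.
\end{equation}

Assume this for a moment. Take the $2^n$ dyadic cubes $Q$ of side $2^N$ having a vertex at the origin, with $N$ so large that they cover the supports of all $f_j$.
Then each $3Q$ contains these supports, and $\La(\vec f\,)=\sum_Q\La_Q$. Iterate (\ref{rec}) starting from these cubes. The total measure of the cubes of the $l$-th generation
is $O(2^{-l})$, so the sum of the corresponding $|\La_P|$ tends to zero. Let ${\mathcal F}$ be the family of the cubes of all generations.
Removing from each of them the cubes of the next generation leaves disjoint sets of at least half the measure.
Hence ${\mathcal S}=\{3Q:Q\in{\mathcal F}\}$ is sparse, and $|\La(\vec f\,)|\le c_{n,m}{\mathcal T}{\mathcal A}_{\vec r,{\mathcal S}}(\vec f\,)$.

Let us prove (\ref{rec}). If one of the averages is zero, take ${\mathcal P}=\emptyset$. Otherwise put
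$$g_j=\frac{f_j\chi_{3Q}}{\lambda\av{f_j}_{r_j,3Q}},\qquad \O=\bigcup_{j=1}^m\{M(|g_j|^{r_j})>18^{-n}\}.$$
By the weak type $(1,1)$ of $M$, we can fix $\lambda=\lambda(n,m)\ge1$ so that $|\O|\le\frac12|Q|$. Every $P\in{\mathcal W}(\O)$ lies in a cube of side $18\ell_P$ that is not contained in $\O$.
Therefore, condition (a) holds for $\vec g$, and so for every $\vec h$ with $|h_j|\le|g_j|$.

Let ${\mathcal P}$ consist of the cubes of ${\mathcal W}(\O)$ that meet $Q$. They lie in $Q$, since $|\O|<|Q|$, and their union is $Q\cap\O$.
Divided by $\lambda^m\prod_j\av{f_j}_{r_j,3Q}$, the difference in (\ref{rec}) equals
\begin{equation}\label{split}
\La(g_1\chi_{Q\setminus\O},g_2,\dots,g_m)+\sum_{P\in{\mathcal P}}\sum_{k=2}^mD_{P,k},
\end{equation}
where
$$D_{P,k}=\La(g_1\chi_P,g_2\chi_{3P},\dots,g_{k-1}\chi_{3P},g_k\chi_{\R^n\setminus 3P},g_{k+1},\dots,g_m).$$
The series over $P$ converges because $\La$ is bounded. We have to bound (\ref{split}) by $c_{n,m}{\mathcal T}|Q|$.

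In the first term write $g_j=g_j\chi_\O+g_j\chi_{\R^n\setminus\O}$ for $j\ge2$ and expand. One of the resulting $2^{m-1}$ tuples is a test tuple of the first kind on $3Q$.
The others are of the second kind, with $i=1$, $X=\R^n\setminus\O$ and $Y=\O$. So the first term is at most $2^{m-1}{\mathcal T}|3Q|$ in absolute value.

Next, split ${\mathcal P}$ into at most $c_n$ subfamilies, in each of which the cubes $3P$ are pairwise disjoint. It suffices to estimate $\sum_{P\in{\mathcal P}'}D_{P,k}$
for a fixed $k$ and a finite part ${\mathcal P}'$ of one subfamily. Let $U=\bigcup_{P\in{\mathcal P}'}3P$. Take independent uniformly distributed random variables
$\xi_P\in\{0,1\}$ and $\theta_{P,j}\in\{-1,1\}$, where $P\in{\mathcal P}'$ and $1<j<k$. Define
\begin{align*}
h_1&=g_1\sum_{P\in{\mathcal P}'}\xi_P\Big(\prod_{1<j<k}\theta_{P,j}\Big)\chi_P,\\
h_j&=g_j\sum_{P\in{\mathcal P}'}\theta_{P,j}\chi_{3P}\qquad(1<j<k),\\
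h_k&=g_k\Big(\frac12\chi_{\R^n\setminus U}+\sum_{P\in{\mathcal P}'}(1-\xi_P)\chi_{3P}\Big),
\end{align*}
and $h_j=g_j$ for $j>k$. Averaging over the signs leaves only the terms with the same cube $P$ in the first $k-1$ places. Also,
${\mathbb E}(\xi_Ph_k)=\frac14g_k\chi_{\R^n\setminus3P}$. Hence
$$\sum_{P\in{\mathcal P}'}D_{P,k}=4\,{\mathbb E}\,\La(\vec h).$$

We have $|h_j|\le|g_j|$ for all $j$. Moreover, $h_1$ and $h_k$ vanish, respectively, outside the sets
$$X=\bigcup_{\xi_P=1}P\quad\text{and}\quad Y=\R^n\setminus\bigcup_{\xi_P=1}3P.$$
If $x\in P\subset X$ and $y\in Y$, then $d(x)\le10\ell_P\le10|x-y|$, and so $d(y)\le11|x-y|$. Thus $\vec h$ is always a test tuple on $3Q$, and
$|\sum_{P\in{\mathcal P}'}D_{P,k}|\le4{\mathcal T}|3Q|$. This proves (\ref{rec}).
\end{proof}

Now we attach a weight tuple to each test tuple.

\begin{lemma}\label{weight}
In the notation of Theorem \ref{main}, let $\vec f$ be a $\vec\rho$-test tuple of the second kind on $Q$. Then there is a weight tuple $\vec v$, with components
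bounded above and away from zero, such that
$$[\vec v\,]\le c_n^{\ka}\e^{-\ga}\quad\text{and}\quad\prod_{j=1}^m\|f_j/v_j\|_{L^{p_j}}\le2\e^{\ga}|Q|.$$
\end{lemma}

\begin{proof}
We may assume that $X\ne\emptyset$. Put $q=1+\e$ and $a=\e^{-\ga/\ka}$, so that $1\le a\le1/\e$. Define
$$G_j=|f_j|^{\rho_j/q},\qquad V_j=1+a(G_j+\e M_qG_j),\qquad \Pi=\prod_{j=1}^mV_j^{1/t_j}.$$
These functions are bounded, and $V_j\ge 1$. Next, let
$$\psi(x)=\min\Big(1,\frac{11\dist(x,X)}{d(x)}\Big)\quad(x\in\O),\qquad \psi(x)=\chi_Y(x)\quad(x\notin\O).$$
By (b), $\psi=0$ on $X$ and $\psi=1$ on $Y$. With the indices $i,k$ from (b), set $\psi_i=\psi$, $\psi_k=1-\psi$, and $\psi_j=0$ for all other $j$. Finally, let
$$v_j=V_j^{1/t_j}\,\Pi^{-\psi_j}.$$
Since $\sum_j\psi_j=1$, this is a weight tuple, and its components are bounded above and away from zero.

On the set where $f_j\ne0$ we have $\psi_j=0$, and so $v_j\ge(aG_j)^{1/t_j}$. As $1-\frac{\rho_j}{qt_j}=\frac{\rho_j}{p_j}$, it follows that
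$|f_j/v_j|\le a^{-1/t_j}|f_j|^{\rho_j/p_j}$. By (\ref{mass}),
$$\prod_j\|f_j/v_j\|_{L^{p_j}}\le 2a^{-\ka}|Q|=2\e^{\ga}|Q|.$$

It remains to estimate $[\vec v\,]$. For a cube $R$ let $S_j(R)=\sup_{R'\supset R}\av{G_j}_{q,R'}$. Then $M_qG_j\ge S_j(R)$ on $R$, and
$$\av{M_qG_j}_R\le c_nq'S_j(R).$$
This is the Coifman-Rochberg estimate \cite{CR}: for $G_j\chi_{3R}$ it is Kolmogorov's inequality, while $M_q(G_j\chi_{\R^n\setminus 3R})\le3^nS_j(R)$ on $R$.
Since $\e q'\le2$, we get
$$\av{V_j}_R\le1+c_naS_j(R)\quad\text{and}\quad \essinf_RV_j\ge1+a\e S_j(R).$$
If $R$ is large, then $S_j(R)\le51^n$ by Lemma \ref{geom}. Therefore,
\begin{align}
\av{V_j}_R&\le c_n\e^{-1}\essinf_RV_j&&\text{for every }R,\label{a1}\\
\av{V_j}_R&\le c_na&&\text{for large }R.\label{large}
\end{align}

Let $R$ be large. Then $v_j\le V_j^{1/t_j}$ and (\ref{large}) give $\prod_j\av{v_j}_{t_j,R}\le(c_na)^\ka=c_n^\ka\e^{-\ga}$.

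Let $R$ be small. Take $x\in R$ with $L=d(x)/\ell_R>100$. Then $R\subset\O$, and since both $d$ and $\dist(\cdot,X)$ are $1$-Lipschitz,
$$\omega:=\sup_R\psi-\inf_R\psi\le 13/L<1.$$
Denote
$$A=\prod_j\av{V_j}_R^{1/t_j},\qquad B=\prod_j\big(\essinf_RV_j\big)^{1/t_j}.$$
We have $\Pi\ge B\ge1$ a.e. on $R$, and $\sum_j\inf_R\psi_j=1-\omega$. Hence
\begin{equation}\label{AB}
\prod_j\av{v_j}_{t_j,R}\le AB^{\omega-1}=A^{\omega}(A/B)^{1-\omega}.
\end{equation}
A cube of side $d(x)$ containing $R$ is large, so (\ref{large}) implies
$$A\le(c_naL^n)^\ka=c_n^\ka\e^{-\ga}L^{n\ka}.$$
By Lemma \ref{geom}, there is an index $l\in\{i,k\}$ for which $G_l=0$ and $M_qG_l\le51^n$ on $R$. Since $a\e\le1$, we obtain $1\le V_l\le c_n$ on $R$.
Using (\ref{a1}) for the remaining indices,
$$A/B\le c_n^\ka\e^{-(\ka-1/t_l)}\le c_n^\ka\e^{-\ga}.$$
Finally, $L^\omega\le L^{13/L}\le e^{13}$. Thus the right-hand side of (\ref{AB}) is at most $c_n^\ka\e^{-\ga}$, and the lemma is proved.
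\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the right-hand side of (\ref{mainest}) is finite. Taking $v_j\equiv1$ in (\ref{W}), we see that $\La$ is bounded and that
$|\La(\vec f\,)|\le\varphi(1)|Q|$ for test tuples of the first kind on $Q$. For a $\vec\rho$-test tuple of the second kind, (\ref{W}) with the weights of
Lemma \ref{weight} gives
$$|\La(\vec f\,)|\le2\e^\ga\varphi(c_n^\ka\e^{-\ga})|Q|.$$
This bounds ${\mathcal T}_{\vec\rho}(\La)$, and Lemma \ref{crit} completes the proof.
\end{proof}

\section{Remarks and complements}
\begin{remark}\label{sharp}
If $\varphi(t)=Ct^\beta$ with $\beta\ge1$, then (\ref{mainest}) says that $\|\La\|_{\vec\rho}=O(\e^{-(\beta-1)\ga})$. This cannot be improved for any choice of the parameters.

\begin{theorem}\label{example}
Let $\vec p$ be admissible for $\vec r$, and let $\beta\ge1$. There exists a form $\La$ that satisfies (\ref{W}) with $\varphi(t)=Ct^\beta$ whenever $[\vec v\,]<\infty$, and for which
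$\|\La\|_{\vec\rho}\ge c\,\e^{-(\beta-1)\ga}$ for all $0<\e\le1$.
\end{theorem}

\begin{proof}
Assume that $t_m=\max_jt_j$, so that $\ga=\sum_{j<m}1/t_j$. Take disjoint unit cubes $Q_k=x_k+[0,1)^n$, $k\ge2$, with $|x_k|\to\infty$, and let
$$E_k=x_k+[0,2^{-k})^n,\qquad F_k=x_k+[1/2,1)^n.$$
Define $\La=\sum_k\La_k$, where
$$\La_k(\vec f\,)=k^{(\beta-1)\ga}\Big(\int_{F_k}f_m\Big)\prod_{j<m}\Big(|E_k|^{\frac1{r_j}-1}\int_{E_k}f_j\Big).$$

Given $\vec v$, put $\si_j=v_j^{t_j}$. Since $\prod_jv_j=1$, H\"older's inequality shows that $\prod_j(\si_j(S)/|S|)^{1/t_j}\ge1$ for every set $S$ of positive finite measure.
So, for a subset $S$ of a cube $R$,
\begin{equation}\label{ainf}
\Big(\frac{|S|}{|R|}\Big)^{\ka}\le[\vec v\,]\prod_{j=1}^m\Big(\frac{\si_j(S)}{\si_j(R)}\Big)^{1/t_j}.
\end{equation}
Apply this to $R=R_l=x_k+[0,2^{-l})^n$ and $S=R_l\setminus R_{l+1}$. For some $j<m$ we get $\si_j(S)\ge c[\vec v\,]^{-1/\ga}\si_j(R_l)$. Multiplying over $0\le l<k$ yields
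$$\prod_{j<m}\Big(\frac{\si_j(E_k)}{\si_j(Q_k)}\Big)^{1/t_j}\le\exp\big(-ck[\vec v\,]^{-1/\ga}\big).$$
From this, by H\"older's inequality,
\begin{align*}
|\La_k(\vec f\,)|&\le k^{(\beta-1)\ga}\exp\big(-ck[\vec v\,]^{-1/\ga}\big)[\vec v\,]\prod_j\|\chi_{Q_k}f_j/v_j\|_{L^{p_j}}\\
&\le C[\vec v\,]^\beta\prod_j\|\chi_{Q_k}f_j/v_j\|_{L^{p_j}}.
\end{align*}
Summing over $k$ and using $\sum_j1/p_j=1$, we obtain (\ref{W}).

Now let $f_j=\chi_{E_k}$ for $j<m$, and $f_m=\chi_{F_k}$. Then
$$\La(\vec f\,)=2^{-n}k^{(\beta-1)\ga}|E_k|^{\sum_{j<m}1/r_j}.$$
A cube meeting both $E_k$ and $F_k$ has side at least $1/4$, and $\sum_j1/\rho_j\ge1+\ka/2$. Therefore,
$\int{\mathcal M}_{\vec\rho}\vec f\le C|E_k|^{\sum_{j<m}1/\rho_j}$ with $C$ independent of $\e$ and $k$. Since $1/r_j-1/\rho_j\le\e/t_j$, (\ref{max}) gives
$\|\La\|_{\vec\rho}\ge ck^{(\beta-1)\ga}2^{-nk\e\ga}$. It remains to take $k=\lceil2/\e\rceil$.
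\end{proof}

For instance, the operator $Tf=\sum_k\sqrt k\,\big(\int_{E_k}f\big)\chi_{F_k}$ satisfies $\|T\|_{L^2(w)}\le c_n[w]_{A_2}$, but it has no $(1,1)$-sparse bound.
\end{remark}

\begin{remark}
The loss in the exponents disappears if the condition $\prod_jv_j=1$ is dropped. Fix $\vec p$ admissible for $\vec r$. For a tuple $\vec u$ of bounded non-negative functions,
let $N(\La,\vec u)$ be the best constant in
$$|\La(h_1u_1,\dots,h_mu_m)|\le N\prod_j\|h_j\|_{L^{p_j}}\qquad(h_j\in L^\infty_c),$$
and define $N({\mathcal A}_{\vec r,{\mathcal S}},\vec u)$ in the same way.

\begin{theorem}\label{two}
A form $\La$ has an $\vec r$-sparse bound if and only if there is $C$ such that
$N(\La,\vec u)\le C\sup_{\mathcal S}N({\mathcal A}_{\vec r,{\mathcal S}},\vec u)$ for all $\vec u$, the supremum being taken over all sparse families.
\end{theorem}

\begin{proof}
Only the ``if'' part needs a proof. Taking $u_j\equiv1$ shows that $\La$ is bounded on $\prod_jL^{p_j}$, which also takes care of test tuples of the first kind.
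Let $\vec f$ be an $\vec r$-test tuple of the second kind on $Q$, and put $u_j=|f_j|^{r_j/t_j}$.

Given $h_j\in L^\infty_c$, let $H_j=\av{h_j}_{p_j,P}$ on each $P\in{\mathcal W}(\O)$, and $H_j=|h_j|$ outside $\O$. Then $\|H_j\|_{L^{p_j}}=\|h_j\|_{L^{p_j}}$.
By (a) and H\"older's inequality, $\av{h_ju_j}_{r_j,P}\le H_j$ on $P$, and $|h_ju_j|\le H_j$ a.e. outside $\O$. Hence, by Lemma \ref{geom},
$${\mathcal M}_{\vec r}(h_1u_1,\dots,h_mu_m)\le c_{n,m}\prod_jM_{r_j}H_j.$$
Since $p_j>r_j$, (\ref{max}) shows that $\sup_{\mathcal S}N({\mathcal A}_{\vec r,{\mathcal S}},\vec u)\le c_{n,\vec p,\vec r}$.
Now write $f_j=h_ju_j$ with $|h_j|=|f_j|^{r_j/p_j}$. By (\ref{mass}), $|\La(\vec f\,)|\le 2Cc_{n,\vec p,\vec r}|Q|$, and Lemma \ref{crit} applies.
\end{proof}
\end{remark}

\begin{remark}
H\"older's inequality bounds a sparse form with intermediate exponents by the two extreme ones, which is the wrong direction for interpolation.
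Test tuples, on the other hand, interpolate exactly.

\begin{theorem}\label{interp}
Let $\vec r^{\,0},\vec r^{\,1}\in[1,\infty)^m$, where $\sum_j1/r_j^0>1$ and $\sum_j1/r_j^1\ge1$. Let $N_0=\|\La\|_{\vec r^{\,0}}$.
Let $N_1=\|\La\|_{\vec r^{\,1}}$ if $\sum_j1/r^1_j>1$, and let $N_1$ be the norm of $\La$ on $\prod_jL^{r_j^1}$ otherwise. Assume that $N_0$ and $N_1$ are finite.
Then, for $0<\theta<1$ and $\frac1{r_j}=\frac{1-\theta}{r_j^0}+\frac{\theta}{r_j^1}$,
$$\|\La\|_{\vec r}\le CN_0^{1-\theta}N_1^{\theta},$$
where $C$ depends only on $n$, $\vec r^{\,0}$ and $\vec r^{\,1}$.
\end{theorem}

\begin{proof}
The form $\La$ is bounded. By Lemma \ref{crit} and (\ref{mass}), ${\mathcal T}_{\vec r^{\,l}}(\La)\le CN_l$ for $l=0,1$.
Let $\vec f$ be an $\vec r$-test tuple on $Q$. Decreasing the moduli of $f_j$ preserves this property, so by the boundedness of $\La$ we may assume that all $f_j$ are simple functions. Set
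$$f_{j,z}=\frac{f_j}{|f_j|}\,|f_j|^{\,r_j\big(\frac{1-z}{r_j^0}+\frac{z}{r_j^1}\big)},$$
with $f_{j,z}=0$ where $f_j=0$. If $\operatorname{Re}z=l\in\{0,1\}$, then $|f_{j,z}|^{r_j^l}=|f_j|^{r_j}$. Hence $\vec f_z$ is an $\vec r^{\,l}$-test tuple on $Q$, with the same $\O,X,Y$.
The function $\La(\vec f_z)$ is entire and bounded in the strip $0\le\operatorname{Re}z\le1$. By the three lines theorem,
$|\La(\vec f\,)|\le CN_0^{1-\theta}N_1^\theta|Q|$. Apply Lemma \ref{crit} once more.
\end{proof}

In particular, for any form $\La$ the set of points $(1/r_1,\dots,1/r_m)$ with $\|\La\|_{\vec r}<\infty$ is convex.
\end{remark}

\begin{remark}
Weighted estimates pass to products of linear operators. Therefore, by Corollary \ref{equiv}, if $T_1$ and $T_2$ satisfy condition (ii) there with $\vec r=(r,s)$, then so does $T_1T_2$.
At the cost of worse exponents, one can also take inverses.

Given $1<p<\infty$, let ${\mathfrak S}_p$ be the class of bounded linear operators on $L^p(\R^n)$ that have an $(r,s)$-sparse bound for some $r<p$ and $s<p'$.
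For $b\in L^\infty$ put $C_b^0T=T$ and $C_b^{k+1}T=[b,C_b^kT]$. Below, $\|\cdot\|$ is the operator norm on $L^p$.

\begin{theorem}\label{wiener}
For a bounded linear operator $T$ on $L^p(\R^n)$ the following conditions are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $T\in{\mathfrak S}_p$;
\item there are $C,\eta>0$ such that $\|e^bTe^{-b}\|\le C$ for all complex-valued $b\in L^\infty$ with $\|b\|_{BMO}\le\eta$;
\item there is $C$ such that $\|C_b^kT\|\le C^{k+1}k!\,\|b\|_{BMO}^k$ for all $b\in L^\infty$ and $k\ge0$.
\end{enumerate}
Consequently, ${\mathfrak S}_p$ is an algebra. If $T\in{\mathfrak S}_p$ and $\Phi$ is holomorphic near the spectrum of $T$, then $\Phi(T)\in{\mathfrak S}_p$.
In particular, if $T\in{\mathfrak S}_p$ is invertible on $L^p$, then $T^{-1}\in{\mathfrak S}_p$.
\end{theorem}

The new implication is (ii)$\Rightarrow$(i). The link between (ii) and (iii) is the conjugation method of \cite{CRW}; see also \cite{BMMST}.

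\begin{proof}
Assume (i). Choose $r<q_1<p$ and $s<q_2<p'$, and then $t<\infty$ with $1/q_1+1/t\le1/r$ and $1/q_2+1/t\le1/s$.
By the John-Nirenberg inequality, $\av{e^b}_{t,Q}\av{e^{-b}}_{t,Q}\le C$ for all $Q$ if $\|b\|_{BMO}$ is small enough. Then
${\mathcal M}_{(r,s)}(e^{-b}f,e^bg)\le CM_{q_1}f\,M_{q_2}g$, and (ii) follows from (\ref{max}).

The entire function $e^{zb}Te^{-zb}$ has the Taylor series $\sum_kz^kC_b^kT/k!$. So (ii) implies (iii) by Cauchy's estimates, and (iii) implies (ii) by summation.

Assume (ii). We apply Theorem \ref{main} with $\vec p=(p,p')$, $t_1=t_2=t$ large and $\e=1$. Only the tuples $\vec v=(e^{-b},e^b)$ with real $b\in L^\infty$ and
$[\vec v\,]\le c_n^{2/t}$ matter in (\ref{mainest}). Let $b_Q$ be the mean of $b$ over $Q$. The two averages $\av{e^{\pm t(b-b_Q)}}_Q$ are at least $1$, and their product is at most $c_n^2$.
Hence $\av{e^{t|b-b_Q|}}_Q\le2c_n^2$, and $\|b\|_{BMO}\le t^{-1}\log(2c_n^2)\le\eta$ for large $t$. Thus (\ref{W}) holds with $\varphi=C$ on $[1,c_n^{2/t}]$ and $\varphi=\infty$ elsewhere.
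We obtain a sparse bound with $1/r=1/p+1/(2t)$ and $1/s=1/p'+1/(2t)$, which proves (i).

Condition (ii) is preserved by sums and products. Next, let $T\in{\mathfrak S}_p$ and $T_b=e^bTe^{-b}$. By (iii), $\|T_b-T\|\le C\|b\|_{BMO}$ when $\|b\|_{BMO}$ is small.
Fix a contour $\Gamma$ surrounding the spectrum of $T$ in the domain of $\Phi$. For small $\|b\|_{BMO}$ the resolvents of $T_b$ are uniformly bounded on $\Gamma$, and
$$e^b\Phi(T)e^{-b}=\frac1{2\pi i}\int_\Gamma\Phi(\zeta)(\zeta-T_b)^{-1}d\zeta.$$
So $\Phi(T)$ satisfies (ii).
\end{proof}

For example, if a Calder\'on-Zygmund operator with a Dini kernel is invertible on $L^2$, then its inverse has an $(r,r)$-sparse bound for some $r<2$.
The same holds for $(I-\mu B)^{-1}$, where $B$ is the Beurling transform and $\|\mu\|_{L^\infty}<1$. Here $r$ must depend on the operator, since for every $p>2$
there is such a $\mu$ for which $I-\mu B$ is not invertible on $L^p$ (see \cite{AIS}).
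\end{remark}

\begin{remark}\label{sub}
Theorem \ref{main} holds also for the form $\int|Tf||g|$ with a sublinear operator $T$, that is, when $|T(f+h)|\le|Tf|+|Th|$ and $|T(\lambda f)|=|\lambda||Tf|$.
Indeed, fix $f$, and put $T_0h=|T(h\operatorname{sgn}f)|$ for real $h\in L^\infty_c$. We use the Hahn-Banach-Kantorovich theorem \cite[Ch.~1]{AB}: a linear map into a Dedekind complete vector lattice,
defined on a subspace and majorized there by a sublinear map, has a linear extension with the same majorant. It gives a real-linear operator $L$ with
$|Lh|\le T_0h$ and $L|f|=|Tf|$. The complexification of $L$ satisfies (\ref{W}) with $2\varphi$, and $\int|Tf||g|=\int L(|f|)|g|$. It remains to apply Theorem \ref{main} to $L$.
Suprema of countably many multilinear operators are handled by the usual linearization.
\end{remark}

\section{Appendix}
Let us prove the implication (ii)$\Rightarrow$(iii) in Corollary \ref{equiv}; see \cite{BFP,CDO,LMO,N} for quantitative results of this type.

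Let $[\vec v\,]\le K$ and $\si_j=v_j^{t_j}$. By (\ref{ainf}), if $S\subset R$ and $|S|\ge\frac12|R|$, then $\si_j(S)\ge(2^\ka K)^{-t_j}\si_j(R)$.
This is the $A_\infty$ condition, and it implies a reverse H\"older inequality (see \cite[Ch.~7]{G}). Hence there are $0<\e\le1$ and $C$, depending only on $K$, $n$ and $\vec t$, such that
$$\prod_j\av{v_j}_{(1+2\e)t_j,R}\le C\quad\text{for all cubes }R.$$
Take $\vec\rho$ as in Theorem \ref{main}, and define $q_j$ by $\frac1{\rho_j}=\frac1{q_j}+\frac1{(1+2\e)t_j}$. Then $\rho_j>r_j$ and $q_j<p_j$. By H\"older's inequality,
$${\mathcal M}_{\vec\rho}\vec f\le C\prod_jM_{q_j}(f_j/v_j).$$
Since $M_{q_j}$ is bounded on $L^{p_j}$, the $\vec\rho$-sparse bound and (\ref{max}) give
$$|\La(\vec f\,)|\le C_K\prod_j\|f_j/v_j\|_{L^{p_j}}.$$
The best such $C_K$ is finite and non-decreasing in $K$, so we may take $\varphi(K)=C_K$.

\end{document}
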